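\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\cE}{{\cal E}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title{Multivalued harmonic functions on ${\bf R}^{n}$ with prescribed polynomial asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Harmonic functions and $1$-forms which are defined only up to sign occur as limits in gauge theory, following Taubes \cite{T1}, and as linear models for branched calibrated submanifolds \cite{He}. When the branch set $\Gamma$ is a smooth submanifold of codimension $2$, such a function is a harmonic section of a flat real line bundle on the complement, with holonomy $-1$ around $\Gamma$. Write $r$ for the distance to $\Gamma$. If a compact $\Gamma\subset\bR^{n}$ is fixed in advance, and the section may behave like $r^{1/2}$, then every harmonic polynomial $F$ occurs as the asymptote at infinity \cite{Sun,HMT}. The applications need the gradient to be bounded. This makes $\Gamma$ an unknown, and leads to a nonlinear question: which $F$ occur, and in how many ways?

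The answer is known for nondegenerate quadratic $F$. Donaldson \cite{D}, by a twistor integral in dimension $3$, and Yan \cite{Y1}, in all dimensions, found solutions branched over ellipsoids. Li, Mashayekhi and Zhang \cite{LMZ} proved that there are no others with smooth compact branch set. The further existence results that we know of are each special in some way. Zhou \cite{Z} treats branch sets which are quadrics. Yan \cite{Y2} glues small ellipsoids into nondegenerate zeros of a harmonic $1$-form. Chen, He and Salm \cite{CHS} prescribe $\Gamma$ but change the metric on a compact set. When $F$ is even under a reflection, and has a fixed sign near infinity in the mirror, the work of Eberle, Ros-Oton and Weiss \cite{ERW} on the thin obstacle problem gives solutions branched inside the mirror.

In this paper we prove a general existence theorem for the Euclidean metric. It holds in every degree and every dimension $n\geq3$, with no assumption of symmetry, smallness or genericity. It bounds the number of solutions from below by a Betti number of the zero set of $F$.

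As in gauge theory, we allow the branch set to be singular. A {\it multivalued harmonic function} on $\bR^{n}$ will consist of:
\begin{itemize}
\item a closed set $\Gamma$ of locally finite $(n-2)$-dimensional Hausdorff measure;
\item a flat real line bundle on $\bR^{n}\setminus\Gamma$, with structure group $\pm1$, which does not extend over any point of $\Gamma$;
\item a harmonic section $u$ such that $|u|$ extends to a locally Lipschitz function vanishing on $\Gamma$.
\end{itemize}
Two of these are regarded as the same if they have the same modulus. For smooth $\Gamma$ this is the class with bounded derivative considered in \cite{D}. For a harmonic polynomial $F$ put
$$ b(F)=\dim H_{n-2}\big(F^{-1}(0);\bZ/2\big), $$
using ordinary homology, defined by compact cycles.

\begin{thm}
Let $F$ be a harmonic polynomial on $\bR^{n}$, $n\geq3$. There are at least $b(F)$ distinct multivalued harmonic functions $u$ on $\bR^{n}$ such that
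\begin{enumerate}
\item the branch set $\Gamma$ is non-empty, compact, $(n-2)$-rectifiable and disjoint from $F^{-1}(0)$;
\item $|u|=O(r^{3/2})$ and $|\nabla u|=O(r^{1/2})$ near $\Gamma$, and $\nabla^{2}u$ is locally square integrable;
\item outside a ball $u$ has a single-valued branch equal to $F+O(|x|^{2-n})$.
\end{enumerate}
\end{thm}

{\bf Remark.} \ By the second item, $du$ is a $\bZ/2$ harmonic $1$-form in the sense of Taubes \cite{T2}. If $n=3$ and the zero set of $F$ is nonsingular, the theorem gives a solution unless that surface is a disjoint union of topological planes. For nondegenerate quadratics $b(F)$ is $0$ or $1$, and it is $1$ exactly for the asymptotes of the Donaldson--Yan solutions. We will see that there is a cubic on $\bR^{3}$ with $b(F)=3$, so uniqueness fails in the very next degree.

Two limitations should be stated. We do not prove that $\Gamma$ is smooth in general, although we do prove this for rotationally symmetric $F$. Also the condition $b(F)\neq0$ is sufficient but, in high degree, not necessary. We give an example in Section 4.4.

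The idea of the proof is that a cycle in $\{F\leq0\}$ encircles a neck of $\{F>0\}$. We look for the function $f$ nearest to $F$ in Dirichlet norm for which this neck is cut. The minimiser vanishes on a hypersurface spanning the neck, and the edge of this hypersurface is the branch set. Cutting can only lower the function, so $f<F$. The cycle used to pose the problem therefore lies where $f<0$, and it leaves no trace in the equations.

Several ingredients come from elsewhere. Expressing a spanning condition by a covering space is Brakke's device for soap films \cite{B}. Free boundary problems with spanning conditions are studied in \cite{NRS}. The relation between $\bZ/2$ harmonic forms and harmonic maps to trees is developed by He, Wentworth and Zhang \cite{HWZ}, and all the local regularity we need comes from the theory of such maps. Here, however, the maps to a tree are defined only locally. In the plane, cuts of this kind go back to Stahl \cite{St}.

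\section{Background}

Let $T$ be the tripod
$$ T=\{(t_{1},t_{2},t_{3}): t_{i}\geq0,\ t_{i}t_{j}=0 \mbox{ for } i\neq j\} $$
with its path metric, and write $|t|=t_{1}+t_{2}+t_{3}$ for the distance to the vertex. A $W^{1,2}$ map $U=(u_{1},u_{2},u_{3})$ from a ball to $T$ is {\it minimising} if it minimises $\sum\int|\nabla u_{i}|^{2}$ for its boundary values. The Dirichlet problem for such maps has a unique solution. The union of two legs of $T$ is a line, and a map into this line is minimising exactly when it is a harmonic function. We call a point {\it regular} if some neighbourhood of it is mapped into two legs. Let $H(x,s)$ be the mean of $|U|^{2}$ over the sphere $\partial B_{s}(x)$.

We use the following known facts.

\begin{prop}
Let $U$ be a minimising map from a ball in $\bR^{n}$ to $T$, not identically zero.
\begin{enumerate}
\item[(a)] $U$ is locally Lipschitz. A sequence of minimising maps which is bounded in $L^{2}$ has a subsequence converging locally uniformly to a minimising map.
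\item[(b)] The functions $u_{i}$ and $|U|^{2}$ are subharmonic. So is the squared distance between two minimising maps.
\item[(c)] $H(x,s)$ is positive and nondecreasing in $s$, and $\log H$ is a convex function of $\log s$. The order
$$ \kappa(x)=\lim_{s\to0}\ \frac{1}{2}\,\frac{d\log H}{d\log s} $$
is upper semicontinuous, jointly in the point and the map. If $U(x)=0$, normalised rescalings of $U$ about $x$ converge along subsequences to non-zero homogeneous minimising maps of degree $\kappa(x)$, called tangent maps.
\item[(d)] Every point outside the closed set $\Sigma=\{\kappa\geq3/2\}$ is regular. The set $\Sigma$ is $(n-2)$-rectifiable and has locally finite $(n-2)$-dimensional measure.
\end{enumerate}
\end{prop}

Items (a)--(c), and the regularity of points of order $1$, are due to Gromov and Schoen \cite{GS}; see also \cite{CL}. The absence of orders between $1$ and $3/2$ is due to Soave and Terracini \cite{ST}; see also \cite[Section 3]{OV}. The last sentence of (d) is due to Alper \cite{A}.

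By (c), $U$ does not vanish on any open set. Together with (d), this shows that its zero set has Lebesgue measure zero. We will also use the classical fact that a closed set of locally finite $(n-2)$-dimensional measure is removable for bounded harmonic functions.

\begin{lem}
Let $v$ be a function on $\bR^{n}$, not identically zero, which near each point is equal to $|U|$ for some minimising map $U$. Let $\Gamma$ be the set of points near which $v$ is not the modulus of a harmonic function. Then $v=|u|$ for a multivalued harmonic function $u$ with branch set $\Gamma$. The set $\Gamma$ is rectifiable, and the second item of Theorem 1 holds locally.
\end{lem}

The function $v$ vanishes on no open set. So two harmonic functions with modulus $v$ on a ball agree up to a constant sign, and these signs define the line bundle and the section $u$ on $\bR^{n}\setminus\Gamma$. The set $\Gamma$ is closed and is locally contained in $\Sigma$. If the bundle extended over a point of $\Gamma$ then $u$ would extend harmonically over that point, contrary to the definition of $\Gamma$.

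At $x\in\Gamma$ item (c) gives $H(x,s)\leq Cs^{3}$, locally uniformly in $x$. Since $v^{2}$ is subharmonic, $|u|=O(r^{3/2})$. The gradient estimate for harmonic functions then gives $|\nabla u|=O(r^{1/2})$.

Thus $q=|\nabla u|^{2}$ is continuous and vanishes on $\Gamma$. Away from $\Gamma$ it satisfies $\Delta q=2|\nabla^{2}u|^{2}$. Take smooth convex functions $\Phi_{j}$ which vanish near $0$ and whose derivatives increase to $1$ on $(0,\infty)$. For a cut-off function $\chi\geq0$ we have
$$ 2\int\chi\,\Phi_{j}'(q)\,|\nabla^{2}u|^{2}\leq\int\Phi_{j}(q)\,\Delta\chi\leq\int q\,|\Delta\chi|. $$
Letting $j\to\infty$ completes the proof.

\medskip

The next lemma says that a component which is relatively small must vanish. Near points of order $1$ this is familiar from \cite{GS,CKL}. We need it for any order, since the zero set of $F$ may be singular at infinity.

\begin{lem}
For each $K\geq1$ there is an $\epsilon>0$ with the following property. Suppose that $U$ is minimising on a ball containing $\overline{B_{2s}(x)}$, that $H(x,2s)\leq KH(x,s)$, and that $u_{2}^{2}\leq\epsilon H(x,s)$ on $B_{s}(x)$. Then $u_{2}(x)=0$.
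\end{lem}

We omit the centre $x$ from the notation. By convexity, $H(2t)\leq KH(t)$ for all $t\leq s$. Choose $\eta>0$ with $(2^{n}\eta)^{2}K\leq1/2$. We claim that if $\epsilon$ is small enough, depending only on $K$ and $n$, then
\begin{equation}
{\rm Vol}\,\{y\in B_{t}:|U(y)|^{2}\leq\epsilon H(t)\}\leq\eta\,{\rm Vol}\,B_{t}
\qquad\mbox{for all } t\leq s.
\end{equation}
If not, take counterexamples with $\epsilon\to0$ and rescale them so that $t=1$ and $H(1)=1$. They are bounded in $L^{2}(B_{2})$, so a subsequence converges uniformly on $\overline{B_{1}}$. The limit is a non-zero minimising map whose zero set has positive measure, which is impossible.

Put $\theta(t)=\sup_{B_{t}}u_{2}^{2}/H(t)$ and suppose that $\theta(t)\leq\epsilon$. Where $u_{2}>0$ we have $|U|=u_{2}$. So by (1), $u_{2}$ vanishes on all but a fraction $\eta$ of $B_{t}$. The mean value inequality gives
$$ \sup_{B_{t/2}}u_{2}\leq2^{n}\eta\,\sup_{B_{t}}u_{2}, $$
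and hence $\theta(t/2)\leq\theta(t)/2$. By induction $\theta(2^{-j}s)\to0$. But if $u_{2}(x)>0$ then $\theta(t)\to1$ as $t\to0$. This proves the lemma.

\section{Proof of Theorem 1}

All homology groups have coefficients in $\bZ/2$, and $B_{s}$ now denotes a ball about the origin. We may assume that $F$ has degree $d\geq1$. The sets $\{F\leq0\}$ and $\{F\geq0\}$ are semi-algebraic, so they are subcomplexes of a triangulation of $\bR^{n}$. Since $n\geq3$, the Mayer--Vietoris sequence gives
\begin{equation}
b(F)=b_{-}+b_{+},
\end{equation}
where $b_{-}=\dim H_{n-2}(\{F\leq0\})$ and $b_{+}=\dim H_{n-2}(\{F\geq0\})$. We will construct $b_{-}$ solutions and then apply the result to $-F$.

By semi-algebraic triviality \cite[Section 9.3]{BCR} there is an $R$ such that, outside $B_{R}$, the partition of $\bR^{n}$ by the sign of $F$ is homeomorphic to a product with $[R,\infty)$, by a map preserving $|x|$. Set
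$$ A=\{F\leq0\}\cap\overline{B_{R}},\qquad \Omega=\bR^{n}\setminus A=\{F>0\}\cup\{|x|>R\}. $$
The compact set $A$ is a deformation retract of $\{F\leq0\}$, so Alexander duality gives
\begin{equation}
\dim H^{1}(\Omega)=b_{-}.
\end{equation}
Also, every component of $\{F>0\}\cap\{|x|>R\}$ is unbounded.

Fix a non-zero class $\alpha\in H^{1}(\Omega)$ and let $L$ be the corresponding flat real line bundle. The region $\{|x|>R\}$ is simply connected, and we fix a flat trivialisation of $L$ there. Let $\rho\geq2(R+1)$ be a parameter, to be chosen later. Write $\dot{H}^{1}$ for the completion of $C_{c}^{\infty}(\bR^{n})$ in the Dirichlet norm, which embeds in $L^{2n/(n-2)}$. Write $f^{\pm}=\max(\pm f,0)$.

Say that a pair $(f,g)$ is {\it admissible} if $f\in F+\dot{H}^{1}$, $g$ is a $W^{1,2}_{\rm loc}$ section of $L$ over $\Omega$, and
\begin{equation}
|g|=f^{+}\ \mbox{ on }\Omega,\qquad g\geq0\ \mbox{ on }\{|x|>2\rho\}.
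\end{equation}
For continuous pairs, the first condition says that $f$ cannot be positive all along a loop on which $\alpha$ is non-zero. We minimise
$$ \cE(f)=\int_{\bR^{n}}|\nabla(f-F)|^{2} $$
over admissible pairs.

\begin{lem}
The minimum is attained, and it is at most a constant $C_{0}$ independent of $\alpha$ and $\rho$. If $(f,g)$ is a minimiser then $f$ is subharmonic on $\bR^{n}$ and $f<F$ everywhere.
\end{lem}

Let $\chi\geq0$ be a smooth function which vanishes near $\overline{B_{R}}$ and equals $1$ outside $B_{R+1}$. The pair $(\chi F,\chi F^{+})$ is admissible, and we take $C_{0}=\cE(\chi F)$. Along a minimising sequence, $f-F$ is bounded in $\dot{H}^{1}$. Since $|g|=f^{+}$ and $|\nabla g|=|\nabla f^{+}|$ almost everywhere, $g$ is bounded in $W^{1,2}_{\rm loc}(\Omega)$. A subsequence converges weakly and almost everywhere. The conditions (4) pass to the limit, which is therefore a minimiser.

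Let $\varphi\geq0$ be a test function on $\bR^{n}$ and let $t>0$. In any flat trivialisation put
$$ f_{t}=f-t\varphi,\qquad g_{t}=(g-t\varphi)^{+}-(g+t\varphi)^{-}. $$
The second expression is odd in $g$, so it defines a section of $L$. It has modulus $(|g|-t\varphi)^{+}=f_{t}^{+}$, and it is non-negative wherever $g$ is. So $(f_{t},g_{t})$ is admissible. Differentiating $\cE(f_{t})$ at $t=0$ gives $\int\nabla(f-F)\cdot\nabla\varphi\leq0$. Thus $f$ is subharmonic, and we take its upper semicontinuous representative.

Now $F-f$ is superharmonic and lies in $\dot{H}^{1}$. Testing with its negative part shows that it is non-negative. So it is either positive everywhere or identically zero.

Suppose that $f=F$. Then $g/F$ is a $W^{1,2}_{\rm loc}$ section of unit length over $\{F>0\}$, so it is parallel. It equals $+1$ for $|x|>2\rho$. It therefore equals $+1$ on all of $\{F>0\}\cap\{|x|>R\}$, because each component of that set is unbounded. Together with the fixed trivialisation over $\{|x|>R\}$, it trivialises $L$ over $\Omega$. This contradicts $\alpha\neq0$, and the lemma is proved.

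\medskip

From now on $(f,g)$ is a minimiser.

\begin{lem}
The function $f$ is negative and harmonic on a neighbourhood of $A$. On any ball $B$ with closure in $\Omega\cap B_{2\rho}$, and in any flat trivialisation of $L$, the map
$$ U=(g^{+},g^{-},f^{-}):B\to T $$
is minimising, and $|U|=|f|$.
\end{lem}

On $A$ we have $f<F\leq0$. Since $f$ is upper semicontinuous and $A$ is compact, $f<-\delta$ on a neighbourhood of $A$ for some $\delta>0$. In this neighbourhood we can change $f$ by a small multiple of any test function without changing $g$. So $f$ is harmonic there.

Let $V=(v_{1},v_{2},v_{3})$ be a map from $B$ to $T$ with the same boundary values as $U$. Replace $(f,g)$ on $B$ by
$$ \tilde{f}=v_{1}+v_{2}-v_{3},\qquad \tilde{g}=v_{1}-v_{2}. $$
The new pair is admissible. Since $F$ is harmonic and $\tilde{f}-f\in W^{1,2}_{0}(B)$,
$$ 0\leq\cE(\tilde{f})-\cE(f)=\int_{B}|\nabla\tilde{f}|^{2}-\int_{B}|\nabla f|^{2}=\int_{B}\sum|\nabla v_{i}|^{2}-\int_{B}\sum|\nabla u_{i}|^{2}. $$
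This proves the lemma.

\medskip

We next show that the cut stays away from the artificial boundary $|x|=2\rho$.

\begin{lem}
If $\rho$ is large enough, depending only on $F$ and $R$, then $g\geq0$ and $f$ is harmonic on $\{|x|>\rho\}$. Moreover $f-F=O(|x|^{2-n})$.
\end{lem}

Constants below do not depend on $\alpha$ or $\rho$. We use the fixed trivialisation on $\{|x|>R\}$. By Lemma 4 and Proposition 1(b), $g^{-}$ is subharmonic on $\{R<|x|<2\rho\}$. It has zero trace on $|x|=2\rho$, and on $|x|=R+1$ it satisfies $g^{-}\leq f^{+}\leq F^{+}$. By the maximum principle
\begin{equation}
g^{-}\leq C_{1}\quad\mbox{ on }\{|x|\geq R+1\}.
\end{equation}

Let $|x|=\rho$, and consider the balls $B_{\rho/8}(x)$ and $B_{\rho/2}(x)$. As $\rho\to\infty$ the polynomials $\rho^{-d}F(\rho\,\cdot)$ converge to the leading term of $F$, which vanishes on no ball. So for large $\rho$ the mean of $F^{2}$ over either ball lies between two positive multiples of $\rho^{2d}$, uniformly in $x$. By the Sobolev and H\"older inequalities and the bound $\cE(f)\leq C_{0}$, the mean of $(f-F)^{2}$ over either ball is $O(\rho^{2-n})$.

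The map $U$ is minimising on $B_{\rho/2}(x)$ and $|U|=|f|$. Since $H(x,s)$ is nondecreasing in $s$, we get
$$ H(x,\rho/8)\geq C_{2}^{-1}\rho^{2d},\qquad H(x,\rho/4)\leq C_{2}\,\rho^{2d}. $$
Apply Lemma 2 with $s=\rho/8$, $K=C_{2}^{2}$ and $u_{2}=g^{-}$. By (5) its hypotheses hold once $\rho$ is large. Hence $g^{-}$ vanishes on the sphere $|x|=\rho$. By the maximum principle it vanishes outside this sphere.

Thus $g=f^{+}$ on $\{|x|>\rho\}$. If $\varphi$ is any test function supported in this region, replacing $(f,g)$ there by $(f+\varphi,(f+\varphi)^{+})$ gives an admissible pair. So $f$ is harmonic there. Finally, a harmonic function which lies in $L^{2n/(n-2)}$ on the exterior of a ball is $O(|x|^{2-n})$. The lemma is proved.

\medskip

Fix such a $\rho$, the same for all $\alpha$. The regions covered by Lemmas 4 and 5 fill up $\bR^{n}$. Where $f$ is harmonic, $(f^{+},0,f^{-})$ is a minimising map. So Lemma 1 applies to $|f|$, and gives a multivalued harmonic function $u$ with $|u|=|f|$.

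By Lemma 5 its branch set $\Gamma$ lies in $\overline{B_{\rho}}$, and outside this ball $f$ is a branch of $u$ with the required asymptotics. On $\Gamma$ we have $0=f<F$. If $\Gamma$ were empty then $u$ would be an entire harmonic function, and with the right choice of sign $u-F$ would tend to zero at infinity. Then $u=F$, so $f=F$ outside a ball, contradicting Lemma 3. Hence $u$ has all three properties in Theorem 1.

It remains to count the solutions. Different classes $\alpha$ may give the same function $f$, and the next lemma controls this. Note first that $f$ is continuous, and is harmonic wherever it is non-zero. So by the maximum principle every component of $\{f\neq0\}$ is unbounded.

\begin{lem}
There is a loop $c$ in $\Omega$ with the following property. If $\beta\in H^{1}(\Omega)$ is non-zero, and the problem for $\beta$ has a minimiser $(f,g')$ with the same function $f$, then $\beta(c)=1$.
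\end{lem}

The function $f$ is not harmonic on all of $\bR^{n}$, since $f-F$ tends to zero at infinity and is not zero. The set $\Sigma$ is removable, so there is a point $x_{0}\notin\Sigma$ near which $f$ is not harmonic. This point lies in $\Omega\cap B_{2\rho}$ and is regular for $U$. If one of the two legs used near $x_{0}$ were the third, $f$ would be harmonic there. So near $x_{0}$ the section $g$ is harmonic, $f=|g|$, and $g(x_{0})=0$. Also $\nabla g(x_{0})\neq0$, since otherwise $\kappa(x_{0})\geq2$.

Each side of the hypersurface $\{g=0\}$ at $x_{0}$ lies in an unbounded component of $\{f>0\}$. Hence there is a path in $\{f>0\}\cup\{x_{0}\}$, with both ends in $\{|x|>2\rho\}$, which passes through $x_{0}$ once and crosses the hypersurface there. It lies in $\{F>0\}$ because $f<F$. Join its ends inside $\{|x|>2\rho\}$ to form a loop $c$ in $\Omega$.

Now let $(f,g')$ be a minimiser for $\beta$. Near $x_{0}$ we have $f^{-}=0$, so $g'$ is harmonic there by Lemma 4. Since $|g'|=|g|$, it equals $\pm g$ in local trivialisations. Thus along the path $g'$ vanishes only at $x_{0}$, where it changes sign. At both ends it is positive in the trivialisation at infinity. So the holonomy around $c$ is $-1$, as claimed.

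\medskip

We construct functions $f_{1},\dots,f_{b_{-}}$ inductively. Suppose that $k<b_{-}$ and that $f_{1},\dots,f_{k}$ have been found, with loops $c_{1},\dots,c_{k}$ given by Lemma 6. By (3) there is a non-zero class $\alpha$ which vanishes on all these loops. Let $f_{k+1}$ be a minimiser for $\alpha$. By Lemma 6 it is different from $f_{1},\dots,f_{k}$.

Applying the construction to $-F$ and changing sign gives $b_{+}$ further functions. These are greater than $F$, so they differ from the first ones.

Finally, suppose that two of these $b_{-}+b_{+}$ functions have the same modulus. Outside a ball both are harmonic and asymptotic to $F$, so they agree there. Every component of their common non-zero set is unbounded, so they agree everywhere. Thus the resulting multivalued functions are all distinct, and by (2) the proof of Theorem 1 is complete.

\section{Further discussion and results}

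\subsection{Uniqueness and smoothness}

The construction attaches a definite solution to each class.

\begin{prop}
For each non-zero $\alpha\in H^{1}(\Omega)$ the minimising function $f$ is unique.
\end{prop}

Let $(f,g)$ and $(\tilde{f},\tilde{g})$ be minimisers. Changing the local trivialisation of $L$ interchanges the first two legs of $T$, which is an isometry. So the distance between the two local maps to $T$ is a well-defined function on $\Omega$. Near $A$, and for $|x|>\rho$, it is equal to $|f-\tilde{f}|$, and we use this formula to extend it over $A$. Its square is subharmonic on $\bR^{n}$ and tends to zero at infinity. So it vanishes, which proves the proposition.

\medskip

Near a point of order exactly $3/2$, Ognibene and Velichkov \cite{OV} show that $\Gamma$ is a $C^{1,\gamma}$ submanifold of codimension $2$, for some $\gamma>0$. It is natural to ask whether, for $n=3$ and generic $F$ of a given degree, all points of $\Gamma$ are of this kind. We have not proved this. In the presence of rotational symmetry, smoothness holds without any genericity assumption.

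\begin{prop}
If $F$ is invariant under $SO(n-1)$ then, for each solution constructed in Section 3, the branch set is a finite union of round $(n-2)$-spheres.
\end{prop}

The group is connected, so it fixes $\alpha$. By Proposition 2 the function $f$ is invariant, and so is $\Gamma$. Suppose that $\Gamma$ contains infinitely many orbits. Then there are distinct points $x_{j}\to x$ of $\Gamma$ lying in one closed meridian half-plane. Rescale about $x$ by the distances $|x_{j}-x|$. Along a subsequence we get a tangent map $V$, and a unit vector $y$ in the meridian plane such that the ray through $y$ lies in the set $\Sigma$ of $V$. There are three cases.

If $x$ is not on the axis then $|V|$ is invariant under translations tangent to the orbit of $x$. If $x$ is on the axis and $y$ is not, then $|V|$ is invariant under rotations, which move $y$. In both cases $\Sigma$ contains a set of dimension $n-1$, contradicting Proposition 1(d).

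If $x$ and $y$ are both on the axis, let $W$ be a tangent map of $V$ at $y$. Then $|W|$ is homogeneous, and is invariant under rotations and under translations along the axis. So it is a non-zero multiple of a positive power of the distance to the axis. Such a function is not harmonic off the axis, whereas $|W|$ is harmonic where it is positive.

Hence $\Gamma$ is a finite union of orbits. None of them is a point, because a punctured ball in $\bR^{n}$ is simply connected. The proposition follows.

\subsection{Some examples}

Let $F=P+c$, where $P$ is a non-constant homogeneous harmonic polynomial and $c>0$. The set $\{F\geq0\}$ is star-shaped, and $\{F\leq0\}$ is homotopy equivalent to $\{P<0\}\cap S^{n-1}$. By (2) and Alexander duality in the sphere,
$$ b(P+c)=\big(\mbox{number of components of }\{P\geq0\}\cap S^{n-1}\big)-1. $$
For a nondegenerate quadratic form $P$ this is $1$ if $P$ has exactly one positive eigenvalue, and $0$ otherwise. The first case consists of the asymptotes found in \cite{D,Y1}. By \cite{LMZ}, the number of solutions with smooth, non-empty, compact branch set is therefore exactly $b(F)$ for nondegenerate quadratics.

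Now take coordinates $(X,Y,Z)$ on $\bR^{3}$ and the harmonic cubic
$$ F=XYZ+(X^{3}-3XY^{2})+(Y^{3}-3X^{2}Y)-3X-3Y+1. $$
Over each open quadrant of the $(X,Y)$-plane its zero set is a graph. On each of the two coordinate axes of that plane, $F$ restricts to $t^{3}-3t+1$, which has two positive roots and one negative root. Over each of these six points the zero set contains a vertical line. It is nonsingular along the line, which joins the graphs over the two adjacent quadrants.

So the zero set is a connected open surface made of four discs glued along six lines. Its Euler characteristic is $-2$, so $b(F)=3$. Theorem 1 gives three different branched solutions with this one asymptote.

\subsection{Comparison with the twistor formula}

For rotationally symmetric polynomials on $\bR^{3}$ the number $b(F)$ can be seen in another way. Put $\sigma^{2}=X^{2}+Y^{2}$ and $p(\zeta)=F(0,0,\zeta)$, a polynomial of degree $d$. Then
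$$ F=\frac{1}{2\pi}\int_{0}^{2\pi}p(Z+i\sigma\cos\theta)\,d\theta. $$

Suppose that the zero set of $F$ is nonsingular and that $p$ has distinct roots, $k$ of them real. In a meridian half-plane the zero set has $d$ ends at infinity, because the Legendre polynomial of degree $d$ has $d$ simple roots. By the maximum principle it has no compact components. So it consists of $k$ arcs from the axis to infinity and $(d-k)/2$ arcs with both ends at infinity. The former sweep out planes and the latter cylinders. Thus $b(F)$ is the number of conjugate pairs of non-real roots of $p$.

Each such pair gives an explicit solution, by a small variation of the formula in \cite[Section 4.1]{D}. (Formulae of this kind are classical in the theory of elastic contact.) After a translation and a dilation the roots are $\pm i$. Define $\arctan$ using cuts along the imaginary axis from $\pm i$ to infinity, and set
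$$ \psi(\zeta)=\frac{2}{\pi}\,p(\zeta)\arctan\zeta+p_{1}(\zeta),\qquad
\phi=\frac{1}{2\pi}\int_{0}^{2\pi}\psi(Z+i\sigma\cos\theta)\,d\theta. $$
Here $p_{1}$ is the polynomial part at infinity of $(2/\pi)\,p(\zeta)\arctan(1/\zeta)$. The function $\phi$ is harmonic away from $\{Z=0,\ \sigma\geq1\}$.

For $\pm{\rm Re}\,\zeta>0$ and $|\zeta|>1$ we have $\psi=\pm p+\sum_{l\geq0}a_{l}\zeta^{-l-1}$, with the same coefficients $a_{l}$ for both signs. They are not all zero. Laplace's integral for the Legendre polynomials $P_{l}$ then gives, on $\{|x|>1\}$,
$$ {\rm sign}(Z)\,\phi=F+\sum_{l\geq0}a_{l}\,|x|^{-l-1}P_{l}(Z/|x|). $$
So $\phi$ continues across $\{Z=0,\ \sigma>1\}$ with a change of sign, and defines a multivalued function asymptotic to $F$ and branched along the unit circle. Because $p(\pm i)=0$, the derivative $\psi'$ has only logarithmic singularities, and so $\nabla\phi$ is bounded near the circle.

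In this class, then, the twistor formula produces exactly $b(F)$ solutions of this form, one for each pair of roots. Theorem 1 shows that at least this many solutions exist without any symmetry.

\subsection{The converse}

These examples might suggest that a solution exists only when $b(F)\neq0$. That is false.

\begin{prop}
For large $d$ the harmonic polynomial
$$ F=1+Z^{2}-\tfrac{1}{2}(X^{2}+Y^{2})+(4/5)^{d}\,{\rm Re}\,(X+iY)^{d} $$
has $b(F)=0$, but it is the asymptote of a multivalued harmonic function with non-empty compact branch set.
\end{prop}

In polar coordinates $(\sigma,\vartheta)$ on the plane, $F=Z^{2}+h$ where
$$ h=1-\sigma^{2}/2+(4\sigma/5)^{d}\cos d\vartheta. $$
For $d\geq2$ the function $h$ is positive along the $d$ rays on which $\cos d\vartheta=1$. Let $\sigma_{1}$ be the positive root of $1-\sigma^{2}/2-(4\sigma/5)^{d}$. Between two consecutive rays, the set $\{h\leq0\}$ meets the circle of radius $\sigma$ in an arc if $\sigma>\sigma_{1}$, in a point if $\sigma=\sigma_{1}$, and not at all if $\sigma<\sigma_{1}$. So $\{h\leq0\}$ consists of $d$ topological half-planes. The zero set of $F$ is its double, which consists of $d$ planes. Hence $b(F)=0$.

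Let $F_{0}=1+Z^{2}-\sigma^{2}/2$, and let $f_{0}={\rm sign}(Z)\,\phi$ be the function of Section 4.3 for $p=1+\zeta^{2}$. Up to a constant factor this is Donaldson's circular solution. It vanishes on the unit disc in the plane $Z=0$. There $\phi_{Z}=(4/\pi)\sqrt{1-\sigma^{2}}$ by \cite[Section 4.3]{D}. So $F_{0}-f_{0}$ is the potential of a positive measure on that disc. On the rest of the plane,
$$ f_{0}=\frac{1}{2\pi}\int_{\sigma|\cos\theta|>1}(1-\sigma^{2}\cos^{2}\theta)\,d\theta<0. $$

Let $D$ be the closed disc of radius $6/5$ in the plane $Z=0$. On $D$ we have $|F-F_{0}|\leq\delta$, where $\delta=(24/25)^{d}$. Let $f$ be the minimiser of $\cE$ on $F+\dot{H}^{1}$ subject to $f\leq0$ on $D$. This is a classical obstacle problem. The function $f$ is even in $Z$, subharmonic, harmonic off $D$, and at most $F$.

The function $F-f+\delta$ is non-negative and superharmonic, and it is at least $F_{0}=F_{0}-f_{0}$ on the unit disc. By the domination principle it is at least $F_{0}-f_{0}$ everywhere. Hence $f\leq f_{0}+2\delta$ on $D$. For large $d$ it follows that $f$ is negative, and therefore harmonic, near the boundary circle of $D$.

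On a small ball centred at an interior point of $D$, put
$$ U=(f^{+}{\bf 1}_{Z>0},\ f^{+}{\bf 1}_{Z<0},\ f^{-}), $$
and let $V$ be the minimising map with the same boundary values. By uniqueness, $V$ is invariant under reflection in the plane combined with the interchange of the first two legs. So $v_{1}=v_{2}=0$ on the plane, and $v_{1}+v_{2}-v_{3}$ is a competitor for $f$. Hence $U$ is minimising.

Lemma 1 now applies to $|f|$. It gives a multivalued harmonic function asymptotic to $F$, with branch set contained in $D$. Since $f(0)\leq0<F(0)$ we have $f\neq F$, so the branch set is non-empty, as in Section 3. This proves the proposition.

\end{document}
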